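\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\Hm}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\uo}{\underline\omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\Cd}{\mathcal C_{\rm diss}}
\newcommand{\Ce}{\mathcal C_{\rm el}}
\newcommand{\He}{H_{\rm eff}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
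\newcommand{\Dee}{D_{\rm ee}}
\newcommand{\Del}{D_{\rm el}}
\newcommand{\Ds}{D_{\rm s}}
\newcommand{\lr}{\lambda_{\rm r}}
\newcommand{\wto}{\rightharpoonup}

\title{The energy-transport limit of the electron Boltzmann equation for arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Electrons in a crystal which collide with each other and with impurities are described by a Boltzmann equation with a cubic collision operator. In the diffusive scaling its solutions are expected to converge to those of the energy-transport system, the nonlinear form of the laws of Ohm and Fourier. This was known under the hypothesis that the solutions stay uniformly away from $0$ and $1$. We prove it without that hypothesis, along subsequences, globally in time and for all initial data allowed by the Pauli principle. Vacuum and zero temperature may occur. The result includes the self-consistent electric field and the spin, with the singular spin rotation of the Hubbard-Boltzmann equation. For data in local equilibrium the limit agrees with the regular solution of the macroscopic system as long as one exists. We also construct steady states between arbitrary reservoirs and show that all of them obey Fourier's law in the limit. The assumptions on the band hold for nearest neighbor hopping in dimension $d\ge3$.
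\end{abstract}

\section{Introduction}

On macroscopic scales, charge and heat in a crystal are expected to flow according to the laws of Ohm and Fourier, with coefficients computed from a Boltzmann equation. If the dominant collisions conserve the energy of the electron gas, the macroscopic equation is a nonlinear parabolic system for the densities of charge and energy. This \emph{energy-transport system} goes back to Stratton \cite{St}. It was obtained from the Boltzmann equation by formal expansion in \cite{BD,BDeG}; see \cite{Ju} for a survey.

The closest rigorous result is that of Ben Abdallah, Desvillettes and G\'enieys \cite{BDG}. They prove convergence under a hypothesis on the solutions themselves: the distribution function must stay away from $0$ and $1$, uniformly in the scaling parameter. To our knowledge this hypothesis has been neither verified nor removed. Unconditional limit theorems are available for models with one conserved quantity \cite{GP,LT,MT}, and for small fluctuations around a global equilibrium \cite{GSR}. Likewise, the derivations of Fourier's law for steady states in \cite{BK,EGKM} concern small temperature differences. Even the existence theory for the macroscopic system assumes a uniformly positive diffusion matrix \cite{DGJ} or special explicit coefficients \cite{ZJ}.

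Here we prove the limit for arbitrary data. We keep the spin, so the unknown $W(t,x,k)$ takes values in the space $\Hm$ of Hermitian $2\times2$ matrices. The wave number $k$ lies in $\T^d=\R^d/\mathbb Z^d$, the position $x$ in a second copy $X$ of this torus, and the Pauli principle reads $0\le W\le1$. With band energy $\omega$, velocity $v=\nabla\omega$ and scaled mean free path $\ve\in(0,1]$, the equation is
\begin{gather}
\ve^2\partial_tW+\ve\,\cT W=\cC[W]+\Ce W+\ve^2\cS W,\qquad \cT=v\cdot\nabla_x+E\cdot\nabla_k,\label{eq:B}\\
E=\nabla\Delta^{-1}(n-n_D),\qquad n=\int\tr W\,dk .\label{eq:P}
\end{gather}
The doping profile $n_D\in L^\infty(X)$ is given, and $\Delta^{-1}$ annihilates constants. The two linear terms describe elastic scattering and spin relaxation:
\[
\Ce W(k)=\int\sigma(k,k')\big(W(k')-W(k)\big)\,m_{\omega(k)}(dk'),\qquad
\cS W=\gamma\big(\tfrac12\tr W-W\big).
\]
Here $m_s$ is the probability measure proportional to $\delta(\omega(k)-s)\,dk$.

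Collisions between electrons are described by the Hubbard-Boltzmann operator \cite{FMS,LMS}. Write $\tilde W=1-W$, $W_i=W(k_i)$, $\omega_i=\omega(k_i)$, $k_4=k_1+k_2-k_3$ and $\uo=\omega_1+\omega_2-\omega_3-\omega_4$. For $2\times2$ matrices let $Z^\sharp=\tr Z-Z$ be the adjugate, and put $Z\star Z'=\tr(Z^\sharp Z')$. Then
\begin{align}
\cC[W]&=\Cd[W]-i\,[\He[W],W],\notag\\
\Cd[W]&=\tfrac12\{\tilde W,G[W]\}-\tfrac12\{W,G[\tilde W]\},\label{eq:Cd}\\
G[W](k_1)&=\pi\int\delta(\uo)\,(W_3\star W_4)\,\tilde W_2^\sharp\,dk_2\,dk_3,\notag\\
\He[W](k_1)&=-\tfrac12\,{\rm p.v.}\!\int\frac1{\uo}\Big(W_3(\tilde W_2W_4)^\sharp+\tilde W_3(W_2\tilde W_4)^\sharp+{\rm h.c.}\Big)\,dk_2\,dk_3 .\notag
\end{align}
To obtain \eqref{eq:Cd} from the expression in \cite{LMS}, symmetrize in $k_3,k_4$ and polarize the identity $Z(Z'Z)^\sharp=(\det Z)Z'^\sharp$. Multiples of the unit matrix form an invariant class. On it the commutator and $\cS$ vanish, $\Cd$ is the Boltzmann-Nordheim operator, and \eqref{eq:B} is the scalar semiconductor equation. We take \eqref{eq:B} as given; for the microscopic side see \cite{FLMS,MNST}.

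The usual route to a diffusive limit is to show that $W$ differs from a local equilibrium by $O(\ve)$. This requires the entropy production to dominate the squared distance to equilibrium, and it is in that inequality that \cite{BDG} needs its hypothesis. We use instead the main idea of Lukkarinen, Mei and Spohn \cite{LMS}. For $0\le W\le1$, dispersive bounds on the free lattice evolution make both $\Cd$ and the principal value $\He$ Lipschitz in $L^2(dk)$. The constants do not deteriorate when $W$ approaches $0$ or $1$. In \cite{LMS} this serves to compare two solutions of the homogeneous equation.

We use it to compare a solution with its mirror image $W(t,x,-k)$. Elastic scattering makes their difference $O(\ve)$. The odd part of $\cC[W]$ is therefore $O(\ve)$, however slowly the even part relaxes, and only the odd part of the equation is needed to determine the currents. It then suffices to prove local equilibrium without any rate. The obstacle there is that the cubic gain term need not be compact, since it can transmit fast oscillations in the energy variable. For fermions this term turns out to have a favorable sign.

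Several other ingredients are borrowed. The splitting into even and odd parts is classical in linear transport theory, see \cite{JPT}. The use of the div-curl lemma follows \cite{MM,LT}, and the passage to the limit in the entropy production follows \cite{BGL}. The matrix H-theorem is from \cite{FMS}. The alternative between Fermi-Dirac states and Fermi seas was proved in the continuum by Lu \cite{Lu}. Truncations in relative entropy arguments were used in a related setting by Fischer \cite{Fi}.

Our proof needs some elastic scattering, of any fixed strength. Without it a cold gas near the bottom of the band almost conserves momentum, and we obtain no bound on the current. Spin relaxation, also of any fixed strength, only serves to exclude degenerate polarized states, and it plays no role in the scalar problem. We do not claim uniqueness of weak solutions.

The results are stated in Sec.~\ref{sec:main}. Sections~\ref{sec:coll} and~\ref{sec:ent} concern functions of $k$ alone, and Sec.~\ref{sec:ivp} constructs the solutions of \eqref{eq:B}. The limit is taken in Sec.~\ref{sec:limit}. Regular solutions and steady states are treated in Sec.~\ref{sec:further}.

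\section{Main results}\label{sec:main}

The first three conditions below are those of \cite{LMS}. All four hold for nearest neighbor hopping if $d\ge3$, see Appendix~\ref{sec:nn}.

\begin{assumption}\label{ass}
The rate $\gamma$ is positive. The kernel $\sigma$ is continuous and strictly positive, and $\sigma(k,k')=\sigma(k',k)=\sigma(-k,-k')$. Moreover $d\ge2$, and the following hold.
\begin{itemize}
\item[\rm(DR1)] $\omega$ is continuous and even.
\item[\rm(DR2)] $p_t(y)=\int e^{2\pi iy\cdot k-it\omega(k)}dk$ satisfies $\int_\R\|p_t\|_{\ell^3(\mathbb Z^d)}^3\,dt<\infty$.
\item[\rm(DR3)] For each choice of signs in $\Omega(k_1,k_2,k_3)=\pm\omega_1\pm\omega_2\pm\omega_3\pm\omega_4$, the integral
\[
\int_{(\T^d)^6}e^{i\left(t_1\Omega(k_1,k_2,k_3)+t_2\Omega(k_1,k_2',k_3)+t_3\Omega(k_1',k_2',k_3')+t_4\Omega(k_1',k_2,k_3')\right)}\,dk\,dk'
\]
is an integrable function of $t\in\R^4$.
\item[\rm(DR4)] $\omega$ is real analytic and not constant. For every $s\in I=(\min\omega,\max\omega)$, the vectors $v(k)$ with $\omega(k)=s$ span $\R^d$.
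\end{itemize}
\end{assumption}

This assumption is in force throughout. Matrices carry the Hilbert-Schmidt norm $|\cdot|$. The norms $\|\cdot\|_p$ and the real scalar product $(\cdot,\cdot)$ refer to the variable $k$. We set $\cF=\{W\in L^2(\T^d;\Hm):0\le W\le1\}$.

Since $0\le n\le2$, the field $E$ is bounded and log-Lipschitz in $x$. The vector field $\ve^{-1}(v,E)$ therefore has a unique, measure preserving flow $\Theta_t$. By a \emph{solution} of \eqref{eq:B}--\eqref{eq:P} we mean $W\in C([0,\infty);L^2(X\times\T^d;\Hm))$ with $0\le W\le1$ and
\begin{equation}\label{eq:mild}
W(t)\circ\Theta_t=W(0)+\int_0^t\cQ[W(t')]\circ\Theta_{t'}\,dt',\qquad \cQ[W]=\ve^{-2}\big(\cC[W]+\Ce W\big)+\cS W .
\end{equation}
Such a function solves \eqref{eq:B} in the sense of distributions.

\begin{theorem}\label{th:exist}
For every $\ve\in(0,1]$ and every measurable $W_0$ with $0\le W_0\le1$ there is a solution with $W(0)=W_0$.
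\end{theorem}

We next describe the macroscopic system. For $\lambda=(\alpha,b)$ in $\V=\Hm\times\R$ let $\iota\lambda$ be the function $\alpha+b\,\omega(k)$. The adjoint map gives the \emph{moments}
\[
\iota^*W=u=(\rho,e),\qquad \rho=\int W\,dk,\qquad e=\int\omega\tr W\,dk .
\]
The Fermi-Dirac states are $M_\lambda=f(\iota\lambda)$ with $f(z)=(1+e^{-z})^{-1}$. Their inverse temperature is $-b$ and may have either sign. The \emph{Fermi seas} are the scalar functions $1_{\{\omega<s\}}$ and $1_{\{\omega>s\}}$, $s\in\R$; they include $0$ and $1$. Let $\cM$ be the set of all Fermi-Dirac states and Fermi seas.

Let $\chi_\lambda Z=\partial_\tau f(\iota\lambda+\tau Z)|_{\tau=0}$. This is a positive, boundedly invertible operator on $L^2(\T^d;\Hm)$. For $Y\in\V^d$ put $\Gamma Y=\sum_iv_i\,\iota Y_i$. The linearized collision operator $L_\lambda=\cC'[M_\lambda]+\Ce$ is invertible on odd functions (Lemma~\ref{lem:lin}), and the matrix of transport coefficients is
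\[
K(\lambda)=-\Gamma^*L_\lambda^{-1}\chi_\lambda\Gamma .
\]
The energy-transport system for $u=\iota^*M_\lambda$ and the current $J=(J^\rho,J^e)$ consists of \eqref{eq:P}, with $n=\tr\rho$, and
\begin{gather}
\partial_t\rho+\dv J^\rho=\cS\rho,\qquad \partial_te+\dv J^e=E\cdot\tr J^\rho,\label{eq:bal}\\
J=-K(\lambda)Y,\qquad Y_i=(\partial_i\alpha+bE_i,\ \partial_ib).\label{eq:law}
\end{gather}
For smooth $\lambda$ the chain rule gives $\cT M_\lambda=\chi_\lambda\Gamma Y$. A weak solution has to allow for regions where $\lambda$ is infinite.

\begin{definition}\label{def:weak}
Let $(t,x)\mapsto M(t,x)\in\cM$ be measurable, let $u=\iota^*M$, and let $\cO$ be the set on which $M$ is a Fermi-Dirac state $M_{\lambda(t,x)}$. We call $M$ a weak solution if the following hold.
\begin{enumerate}
\item There is a measurable function $\nabla\lambda$ on $\cO$ such that, for all $\xi\in C_c^1(\V)$, the function $1_\cO\,\xi(\lambda)$ lies in $L^2_{\rm loc}([0,\infty);H^1(X))$ and has gradient $1_\cO\,\xi'(\lambda)\nabla\lambda$.
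\item The function $1_\cO\,\chi_\lambda\Gamma Y$ is locally integrable and equals $\cT M$ as a distribution.
\item The current $J=-1_\cO K(\lambda)Y$ is square integrable on bounded time intervals, and \eqref{eq:bal} holds in the sense of distributions.
\end{enumerate}
\end{definition}

The second condition excludes jumps at the boundary of $\cO$, and it says that the electrochemical force vanishes where the temperature is zero. Our main theorem is the following.

\begin{theorem}\label{th:limit}
Let $W^\ve$ be any solutions of \eqref{eq:B}--\eqref{eq:P}, with $\ve\to0$. There are a subsequence and a weak solution $M$ such that, for every $T<\infty$,
\[
W^\ve\to M\ \text{ in }L^2((0,T)\times X\times\T^d),\qquad
\ve^{-1}\Gamma^*W^\ve\wto J\ \text{ in }L^2((0,\infty)\times X),
\]
and $E^\ve\to E$ uniformly on $[0,T]\times X$. The moments $u(t)$ are weakly continuous in time, and $u(0)$ is the weak limit of $\iota^*W^\ve(0)$. The limit satisfies the entropy inequality \eqref{eq:Hlim}.
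\end{theorem}

In particular, the energy-transport system with its kinetic coefficients has a global weak solution for all initial moments compatible with the Pauli principle. No subsequence is needed as long as a regular solution exists.

\begin{theorem}\label{th:strong}
Let $\bar\lambda:[0,T]\times X\to\V$ be Lipschitz and solve the energy-transport system in the sense of distributions. If $W^\ve(0)\to M_{\bar\lambda(0)}$ in $L^2$, then $W^\ve\to M_{\bar\lambda}$ in $L^2((0,T)\times X\times\T^d)$.
\end{theorem}

The last result concerns a neutral gas between reservoirs whose temperatures, chemical potentials and polarizations are arbitrary.

\begin{theorem}\label{th:steady}
Let $E=0$, let $X\subset\R^d$ be a smooth bounded convex domain with outer normal $\hat n$, and let $\lr:\overline X\to\V$ be Lipschitz. For every $\ve\in(0,1]$, equation \eqref{eq:B} has a time-independent solution $0\le W^\ve\le1$ with
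\[
W^\ve(x,k)=M_{\lr(x)}(k)\qquad\text{for }x\in\partial X,\ v(k)\cdot\hat n(x)<0 .
\]
Every family of such solutions has a subsequence which converges in $L^2(X\times\T^d)$, as $\ve\to0$, to a time-independent weak solution. Along it $\ve^{-1}\Gamma^*W^\ve\wto J$ in $L^2(X)$. For all $\xi\in C_c^1(\V)$, the trace of $1_\cO\,\xi(\lambda)$ on $\partial X$ is $\xi(\lr)$. If $\lr$ is not constant on $\partial X$, then $J\ne0$.
\end{theorem}

Thus the steady current is of the order of the inverse system size, and to this order it is given by \eqref{eq:law}.

\section{Basic properties of the collision operator}\label{sec:coll}

We first record what we use from \cite{LMS}. Let $\kappa_\eta^0(y)=\eta/(y^2+\eta^2)$ and $\kappa_\eta^1(y)=y/(y^2+\eta^2)$.

\begin{proposition}[{\cite[Prop.~3.1, Cor.~3.2, Prop.~5.1, Thm.~2.4]{LMS}}]\label{prop:lms}\
\begin{enumerate}
\item For each $k_1$, the measures $\pi^{-1}\kappa^0_\eta(\uo)\,dk_2\,dk_3$ converge weakly to a measure $\nu_{k_1}$ as $\eta\to0$. Its mass is bounded uniformly in $k_1$. The measure $\mu=dk_1\,\nu_{k_1}$ is carried by $\{\uo=0\}$. It is invariant under $k_1\leftrightarrow k_2$, under $k_3\leftrightarrow k_4$, under exchange of the two pairs, and under reversal of all four momenta.
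\item Let $j\in\{0,1\}$, let $l,l',l''\in\{1,2,3,4\}$ be distinct, and let $\varphi,\varphi',\varphi''$ be bounded. Then
\[
T^j_\eta=\int\kappa^j_\eta(\uo)\,\varphi(k_l)\varphi'(k_{l'})\varphi''(k_{l''})\,dk_1\,dk_2\,dk_3
\]
has a limit $T^j_0$ as $\eta\to0$. There are constants $C$ and $c_\eta\to0$ with
\[
|T_\eta^j|\le C\|\varphi\|_2\|\varphi'\|_2\|\varphi''\|_\infty,\qquad
|T_\eta^j-T^j_0|\le c_\eta\|\varphi\|_2\|\varphi'\|_2\|\varphi''\|_\infty .
\]
\item $\iota^*\cC[W]=0$ for all $W\in\cF$.
\end{enumerate}
\end{proposition}

In \cite{LMS} the second statement is given for one order of the variables and all signs in $\Omega$. Since $\omega$ is even, reflecting variables gives the form above. The measure $\nu_{k_1}$ defines the $\delta$-function in $G$, and $T^1_0$ defines the principal value. All four marginals of $\mu$ have bounded densities. Integrals against $\mu$ are therefore independent of the choice of representatives, and
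\begin{equation}\label{eq:tri}
\Big\|\int\varphi(k_2)\varphi'(k_3)\varphi''(k_4)\,d\nu_{k_1}\Big\|_2\le C\|\varphi\|_2\|\varphi'\|_\infty\|\varphi''\|_\infty ,
\end{equation}
where the $L^2$-norm may be put on any of the factors.

The cubic terms cancel in $\He[W]$ and in $N[W]=G[W]+G[\tilde W]$. We shall use the form
\[
\Cd[W]=G[W]-\tfrac12\{W,N[W]\}.
\]
For $W\in\cF$ both $G[W]$ and $G[\tilde W]$ are nonnegative. Let $\cC^\eta$ denote $\cC$ with the principal value replaced by $\kappa^1_\eta$, and let $\cC^0=\cC$.

\begin{lemma}\label{lem:lip}
Let $W,W',M\in\cF$. Then $\|\cC[W]\|_2\le C$, the derivative $\cC'[M]$ is bounded from $L^2$ to $L^1$ uniformly in $M$, and
\begin{align}
\|\cC[W]-\cC[W']\|_1&\le C\|W-W'\|_2,\label{eq:lip}\\
\|\cC[W]-\cC[W']-\cC'[M](W-W')\|_1&\le C\|W-W'\|_2\big(\|W-M\|_2+\|W'-M\|_2\big),\label{eq:taylor}\\
(W-W',\cC^\eta[W]-\cC^{\eta'}[W'])&\le C\|W-W'\|_2^2+C(c_\eta+c_{\eta'})^2,\label{eq:onesided}
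\end{align}
where $c_0=0$.
\end{lemma}

\begin{proof}
Test $\cC[W]$ against a bounded function. The result is a finite sum of multilinear forms in the entries of $W$. Each is bounded by the $L^2$-norms of any one or two of these arguments, times the supremum norms of the others and of the test function. For $\Cd$ this is the Cauchy-Schwarz inequality for $\mu$. For the commutator it is Proposition~\ref{prop:lms}(2), with the test function absorbed in the factor that depends on $k_1$. Telescoping gives \eqref{eq:lip}, \eqref{eq:taylor} and the bound on $\cC'[M]$.

By \eqref{eq:tri} and Proposition~\ref{prop:lms}(2), the maps $\Cd$ and $\He$ are bounded and Lipschitz from $\cF$ to $L^2$. Regularization changes $\He$ by $O(c_\eta)$ in $L^2$. As in \cite{LMS}, \eqref{eq:onesided} now follows from $\tr(Z[H,Z])=0$, applied with $Z=W-W'$.
\end{proof}

The next lemma describes the effect of oscillations in $k$.

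\begin{lemma}\label{lem:weak}
Let $W_n\in\cF$ converge weakly to $F$, and put $r_n=W_n-F$. Then $\Cd[W_n]\wto\Cd[F]$ and $\cC[W_n]\wto\cC[F]$ in $L^2$. Moreover,
\begin{equation}\label{eq:sign}
\int\tr(r_nN[F]r_n)\,dk\le-(r_n,\Cd[W_n])+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Consider an integral as in \eqref{eq:tri} with uniformly bounded factors, one of which is fixed while another tends weakly to zero. We claim that it tends to zero in $L^2$. By \eqref{eq:tri} we may replace the fixed factor by a trigonometric polynomial, hence by a character. A character of one momentum is a product of characters of the other three. Proposition~\ref{prop:lms}(2) thus allows us to replace $\pi\delta(\uo)$ by $\kappa^0_\eta(\uo)$, at a cost $O(c_\eta)$ uniform in $n$. For this continuous kernel the claim follows from dominated convergence, on integrating the weakly convergent factor first.

The same argument shows that $\He[W_n]\to\He[F]$ and $N[W_n]\to N[F]$ in $L^2$, because these maps are quadratic. In $G[F+r_n]-G[F]$ only the term cubic in $r_n$ survives. Writing $r=r_n$, we obtain, in $L^2$,
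\begin{equation}\label{eq:osc}
\Cd[W_n]=\Cd[F]-\tfrac12\{r,N[F]\}-\pi\int(r_3\star r_4)\,r_2^\sharp\,d\nu_{k_1}+o(1),
\end{equation}
where now $r_i=r(k_i)$. The cubic term tends weakly to zero: test it against a bounded function, use the symmetry of $\mu$, and apply the claim with the test function as the fixed factor. This proves both weak limits.

The scalar product of the last integral in \eqref{eq:osc} with $r$ is $\int(r_1\star r_2)(r_3\star r_4)\,d\mu$. For continuous $r$ it equals
\[
\lim_{\eta\to0}\frac1{2\pi}\int_\R d\tau\,e^{-\eta|\tau|}\int dp\,\Big|\int r(k)\star r(p-k)\,e^{i\tau(\omega(k)+\omega(p-k))}\,dk\Big|^2\ \ge0 .
\]
By approximation in $L^2$ it is nonnegative for all bounded $r$. Since $(r_n,\Cd[F])\to0$, we obtain \eqref{eq:sign}.
\end{proof}

\section{Entropy production and local equilibrium}\label{sec:ent}

Let $\phi(w)=w\log w+\tilde w\log\tilde w$, so that $h=\phi'$ is the inverse of $f$ and $h'\ge4$. The negative entropy $\cH(W)=\int\tr\phi(W)\,dk$ takes values in $[-2\log2,0]$.

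Decompose $W(k_i)=\sum w_iP_i$ into two orthogonal projections of rank one. For each of the sixteen choices of four eigenvalues put
\[
A=w_1w_2\tilde w_3\tilde w_4,\qquad B=\tilde w_1\tilde w_2w_3w_4,\qquad \theta=(P_1\star P_2)(P_3\star P_4)\ge0 .
\]
Let $m$ be the symmetric measure $\sigma(k_1,k_2)\,dk_1\,m_{\omega_1}(dk_2)$, and let $w_\pm$ be the eigenvalues of $W(k)$. With sums running over the choices of eigenvalues, define
\begin{align*}
\Dee(W)&=\frac\pi4\int\sum\theta\,(A-B)\log\frac AB\;d\mu,\\
\Del(W)&=\frac12\int\sum\tr(P_1P_2)\,(w_1-w_2)\big(h(w_1)-h(w_2)\big)\,dm,\\
\Ds(W)&=\frac\gamma2\int(w_+-w_-)\big(h(w_+)-h(w_-)\big)\,dk,
\end{align*}
and $D=\Dee+\Del$. The integrands lie in $[0,\infty]$, and a term is zero whenever a factor in front of the logarithms vanishes. Let $\Pi W(k)=\int W\,dm_{\omega(k)}$ be the orthogonal projection onto functions of $\omega$.

\begin{lemma}\label{lem:D}
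Let $W\in\cF$ and $h_\delta(w)=\log\frac{w+\delta}{\tilde w+\delta}$, $0<\delta\le1$. The three quantities
\[
-(h_\delta(W),\cC[W]),\qquad-(h_\delta(W),\Ce W),\qquad-(h_\delta(W),\cS W)
\]
are bounded below uniformly in $W$ and $\delta$. Their lower limits as $\delta\to0$ are at least $\Dee(W)$, $\Del(W)$ and $\Ds(W)$, respectively. If $W$ stays away from $0$ and $1$, equality holds with $h$ in place of $h_\delta$. Furthermore,
\begin{equation}\label{eq:Dbounds}
\|\Cd[W]\|_2^2\le C\Dee(W),\qquad\|W-\Pi W\|_2^2\le C\Del(W).
\end{equation}
\end{lemma}

\begin{proof}
The commutator is orthogonal to every function of $W$. Inserting the spectral decompositions gives
\begin{equation}\label{eq:spec}
\Cd[W](k_1)=\frac\pi2\int\sum(B-A)\,(P_3\star P_4)\,\{P_1,P_2^\sharp\}\,d\nu_{k_1}.
\end{equation}
By the symmetries of $\mu$, the first quantity is therefore $\frac\pi4\int\sum\theta(A-B)\log(A_\delta/B_\delta)\,d\mu$, where $\delta$ is added to each factor of $A$ and $B$. If $A>B$, then
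\[
(A-B)\log(A_\delta/B_\delta)\ge-A\log(16/A)\ge-16,
\]
and the case $B>A$ is symmetric. So Fatou's lemma applies. The other two quantities are $\Del$ and $\Ds$ with $h$ replaced by the increasing function $h_\delta$, and Fatou's lemma applies again.

The first bound in \eqref{eq:Dbounds} follows from \eqref{eq:spec}, since $|P_1P_2^\sharp|^2=P_1\star P_2$ and $(A-B)^2\le(A-B)\log(A/B)$. For the second, $h'\ge4$ gives
\[
\Del(W)\ge2\int|W_1-W_2|^2\,dm\ge4(\min\sigma)\,\|W-\Pi W\|_2^2.\qedhere
\]
\end{proof}

We now identify the states which produce no entropy.

\begin{proposition}\label{prop:class}
If $F\in\cF$ satisfies $F=\Pi F$, $\Dee(F)=0$ and $\Ds(F)<\infty$, then $F\in\cM$. An element of $\cM$ is determined by its moments.
\end{proposition}

\begin{proof}
Regard $F$ as a function on $I$. By hypothesis, $\mu$-almost everywhere,
\begin{equation}\label{eq:db}
\theta\,(A-B)=0\quad\text{for all choices of eigenvalues.}
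\end{equation}
Given $s_0,s_0'\in I$, use (DR4) to choose $k_1,k_2$ with these energies and with independent velocities. At $k_3=k_1$ the differentials
\[
v(k_1)\,dk_1,\qquad v(k_2)\,dk_2,\qquad v(k_1)\,dk_3,\qquad v(k_2)(dk_1+dk_2-dk_3)
\]
of $\omega_1,\dots,\omega_4$ are independent. So $\omega_1,\omega_2,\omega_3,\uo$ are part of a system of local coordinates, in which $\mu$ has a positive smooth density on $\{\uo=0\}$. Hence there is $\delta>0$ such that \eqref{eq:db} holds at the energies
\begin{equation}\label{eq:quad}
(s,\ s',\ s+y,\ s'-y)\qquad\text{for almost all }(s,s',y)\text{ with }|s-s_0|,\,|s'-s_0'|,\,|y|<\delta .
\end{equation}
Since $\Ds(F)<\infty$, for almost every $s$ either $F(s)=0$, or $F(s)=1$, or both eigenvalues of $F(s)$ lie in $(0,1)$. Let $I_*$ be the set where the last alternative holds.

\emph{Case 1: $I_*$ has positive measure.} Let $s_0'$ be a density point of $I_*$, and let $s_0$ be arbitrary. For every small $y$, the set of $s'$ near $s_0'$ with $s',s'-y\in I_*$ has positive measure. Summing \eqref{eq:db} gives
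\[
(F_1\star F_2)(\tilde F_3\star\tilde F_4)=(\tilde F_1\star\tilde F_2)(F_3\star F_4).
\]
For such $s'$ this shows that $F(s)=0$ if and only if $F(s+y)=0$, and likewise for the value $1$. So the indicator of $I_*$ is almost everywhere constant near $s_0$. As $I$ is connected, $I_*$ has full measure.

Put $Z=h(F)$, with eigenvalues $z_i=h(w_i)$. Condition \eqref{eq:db} now says that $z_1+z_2=z_3+z_4$ whenever $P_1P_2^\sharp\ne0$ and $P_3P_4^\sharp\ne0$. Call the common value $c$. Then $P_1(Z_1+Z_2^\sharp-c)P_2^\sharp=0$ for all $P_1,P_2$, and similarly for the other pair. Thus
\[
Z_1+Z_2^\sharp=Z_3+Z_4^\sharp=c .
\]
It follows that the traceless part of $Z$ is constant. It also follows that, for $z=\tr Z$ and almost every small $y$, the increment $z(s+y)-z(s)$ is almost everywhere independent of $s$ near $s_0$.

Such a measurable function is affine. Indeed, for $\tau\in\R$ the bounded function $\psi=e^{i\tau z}$ satisfies $\psi(s+y)=c_\tau(y)\psi(s)$. Testing in $s$ shows that $c_\tau$ is smooth with $c_\tau(0)=1$, so $\psi$ is an exponential near $s_0$. The case $\tau=1$ shows that $z$ is affine up to a function with values in $2\pi\mathbb Z$. An irrational $\tau$ shows that this function is constant. Hence $F=M_\lambda$ for some $\lambda$.

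\emph{Case 2: $F=1_S$ for some $S\subset I$.} Let $l_{s_0}(y)$ be the measure of $\{s:|s-s_0|<\delta,\ s\in S,\ s+y\notin S\}$. It is continuous in $y$, and \eqref{eq:quad} gives
\[
l_{s_0}(y)\,l_{s_0'}(-y)=0\qquad\text{for }|y|<\delta .
\]
Taking $s_0'=s_0$, we find nonzero $y_n\to0$ of one sign such that $1_S(\cdot+y_n)\ge1_S$ near $s_0$. So $1_S$ is locally monotone and its jumps are isolated. A downward jump at $s_0$ and an upward jump at $s_0'$ would make both factors positive for small $y>0$. There is thus at most one jump, and $F$ is a Fermi sea.

Finally, if $M_\lambda$ and $M_{\lambda'}$ have equal moments, then $(h(M_\lambda)-h(M_{\lambda'}),M_\lambda-M_{\lambda'})=0$, so they coincide. If $W\in\cF$ has the moments of a Fermi sea $M$ with edge $s$, then $\int(\omega-s)\tr(W-M)\,dk=0$. The matrix $(\omega-s)(W-M)$ is semidefinite, with a sign independent of $k$. Hence $W=M$.
\end{proof}

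\begin{proposition}\label{prop:loc}
If $W_n\in\cF$, $D(W_n)\to0$ and $\sup_n\Ds(W_n)<\infty$, then a subsequence converges strongly in $L^2$ to an element of $\cM$.
\end{proposition}

\begin{proof}
Pass to a weak limit $F$. By \eqref{eq:Dbounds} and Lemma~\ref{lem:weak}, $F=\Pi F$ and $\Cd[F]=0$. Lemma~\ref{lem:D} then gives $\Dee(F)=0$. The integrand of $\Ds$ is a symmetric, convex and lower semicontinuous function of $(w_+,w_-)$. Since $w_++w_-$ is linear in the matrix and $|w_+-w_-|$ is a seminorm, it is also convex in the matrix. Therefore $\Ds(F)<\infty$, and $F\in\cM$.

If $F$ is a Fermi sea, then $\|W_n\|_2^2\le\int\tr W_n\,dk\to\|F\|_2^2$, so the convergence is strong. If $F=M_\lambda$, then $N[F](k_1)$ is at least a positive constant times the mass of $\nu_{k_1}$. This mass is positive, because $k_3=k_1$ is a regular zero of $\uo$ whenever $v(k_2)\ne v(k_1)$. By \eqref{eq:sign}, $W_n\to F$ in measure, and hence in $L^2$.
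\end{proof}

\begin{lemma}\label{lem:lin}
The operator $L_\lambda$ is bounded on $L^2$, depends smoothly on $\lambda$, and is invertible on odd functions. The form $\mathfrak q_\lambda(g)=-(\chi_\lambda^{-1}g,L_\lambda g)$ satisfies
\begin{equation}\label{eq:q}
\mathfrak q_\lambda(g)=\lim_{\tau\to0}\tau^{-2}D(M_\lambda+\tau g)\qquad\text{for bounded }g.
\end{equation}
The matrix $K(\lambda)$ is smooth and has positive definite symmetric part. If $g$ is odd and $L_\lambda g=\chi_\lambda\Gamma Y$, then $J=\Gamma^*g$ equals $-K(\lambda)Y$, and
\begin{equation}\label{eq:K}
Y\cdot K(\lambda)Y=\mathfrak q_\lambda(g)\ge c|J|^2
\end{equation}
with $c>0$ independent of $\lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:tri} and Proposition~\ref{prop:lms}(2), the only term of $L_\lambda g$ whose boundedness is in doubt is $[\He[M_\lambda],g]$. We have $\kappa^1_\eta(\uo)=\frac1{2i}\int{\rm sgn}(\tau)\,e^{-\eta|\tau|+i\tau\uo}\,d\tau$. The integral over $k_2,k_3$ of $e^{i\tau\uo}$ times a product of characters is a lattice sum of products of three translates of $p_{\pm\tau}$, with phase factors. It is thus bounded by $\|p_\tau\|_{\ell^3}^3$. By (DR2), $\He$ is a continuous polynomial map from functions with summable Fourier coefficients to $L^\infty$. Since $M_\lambda(k)$ is smooth in $(\lambda,k)$, the operator $L_\lambda$ is bounded and smooth. It preserves parity because $M_\lambda$ is even.

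The matrices $M_\lambda(k)$ have a common eigenbasis, so the commutator vanishes. In this basis $\theta\ne0$ forces opposite spins within each pair, and then $A=B$ on $\{\uo=0\}$. Thus $\cC[M_\lambda]=0=\Ce M_\lambda$. For $W=M_\lambda+\tau g$, Lemma~\ref{lem:D} and the conservation laws give
\[
D(W)=-\big(h(W)-\iota\lambda,\ \cC[W]+\Ce W\big),
\]
and \eqref{eq:q} follows. Since $\Pi$ annihilates odd functions, \eqref{eq:Dbounds} yields $\mathfrak q_\lambda(g)\ge c\|g\|_2^2$ for odd $g$. The Lax-Milgram lemma gives invertibility. Finally, $Y\cdot K(\lambda)Y=-(\Gamma Y,g)=\mathfrak q_\lambda(g)$, and $\Gamma$ is injective by (DR4).
\end{proof}

\section{The initial value problem}\label{sec:ivp}

\begin{proof}[Proof of Theorem \ref{th:exist}]
It suffices to treat $0\le t\le1$ and to iterate. We first prescribe a continuous field $E$ which is uniformly log-Lipschitz in $x$. Following \cite{Do,LMS}, we truncate. Let $\hat W$ be obtained from $W$ by moving each eigenvalue to the nearest point of $[0,1]$, and let $\cQ^\eta$ be $\cQ$ with $\cC^\eta$ in place of $\cC$. For $\eta>0$ the map $W\mapsto\cQ^\eta[\hat W]$ is globally Lipschitz on $L^2(X\times\T^d)$. So the corresponding version of \eqref{eq:mild} has a unique solution $W=W^\eta$.

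Let $\psi$ be an eigenvector of $\hat W(t,x,k)$. If its eigenvalue is $0$, the commutator and all loss terms drop out of $\langle\psi,\cQ^\eta[\hat W]\psi\rangle$, and the remaining terms are nonnegative. If the eigenvalue is $1$, this expression is nonpositive for the same reason. Along almost every characteristic we therefore have
\[
\frac{d}{dt}|W-\hat W|^2=2\tr\big((W-\hat W)\,\cQ^\eta[\hat W]\big)\le0 .
\]
Hence $0\le W^\eta\le1$.

By \eqref{eq:onesided} and Gr\"onwall's lemma, $W^\eta$ converges in $C([0,1];L^2)$ as $\eta\to0$, uniformly with respect to $E$. Call the limit $W$. The regularized Hamiltonians converge to $\He[W]$ in $L^2$, and $[\He[W],W^\eta-W]\to0$ in $L^2$ by dominated convergence. So $W$ satisfies \eqref{eq:mild}. By \eqref{eq:onesided} it is the only solution for this field.

To impose \eqref{eq:P}, consider the functions $0\le n\le2$ which are Lipschitz from $[0,1]$ to $H^{-1}(X)$ with constant $C/\ve$. They form a compact convex subset of $C([0,1];H^{-1})$. If $C$ is large, the map $n\mapsto E\mapsto W\mapsto\int\tr W\,dk$ preserves this set, by the continuity equation.

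This map is continuous. If $n_j\to n$, the fields converge uniformly and have a common log-Lipschitz bound. The flows then converge uniformly, so the composition operators converge strongly on $L^2$. Gr\"onwall's lemma gives convergence of the solutions for each $\eta>0$, and the uniformity in $E$ extends this to $\eta=0$. Schauder's theorem provides a fixed point.
\end{proof}

For any solution, apply the chain rule along characteristics to the trace of a primitive of $h_\delta$, and let $\delta\to0$. Lemma~\ref{lem:D} and Fatou's lemma give
\begin{equation}\label{eq:H}
\int_X\cH(W(t))\,dx+\int_0^t\!\!\int_X\big(\ve^{-2}D(W)+\Ds(W)\big)\,dx\,dt'\le\int_X\cH(W(0))\,dx .
\end{equation}
The double integral is thus at most $2\log2$, whatever the data.

\section{Proof of Theorem \ref{th:limit}}\label{sec:limit}

We pass to subsequences without further mention, and we sometimes omit the index $\ve$ on $W$.

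\medskip\noindent\emph{Step 1: the odd part.} Let $W^\vee(k)=W(-k)$, and put
\[
g^\ve=\frac{W-W^\vee}{2\ve},\qquad W^{\rm ev}=\frac{W+W^\vee}2,\qquad u^\ve=\iota^*W,\qquad J^\ve=\Gamma^*g^\ve=\ve^{-1}\Gamma^*W .
\]
By \eqref{eq:Dbounds} and \eqref{eq:H}, $W-\Pi W$ is $O(\ve)$ in $L^2((0,\infty)\times X\times\T^d)$. Since $\Pi W$ is even, $g^\ve$ is bounded in this space. Let $g$ be its weak limit, and let $J=\Gamma^*g$.

By Proposition~\ref{prop:lms}(3), the triple $(u^\ve,J^\ve,E^\ve)$ satisfies \eqref{eq:bal} exactly. So $u^\ve$ is bounded and equicontinuous in time with values in $H^{-1}(X)$, and it converges in $C([0,T];H^{-1})$ to some $u$. The fields are equicontinuous in $x$, so $E^\ve\to E$ uniformly. The limit satisfies \eqref{eq:P}, \eqref{eq:bal} and the initial condition.

Reflection of $k$ changes the sign of $\cT$ and commutes with the other operators in \eqref{eq:B}. Subtracting the reflected equation, we find
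\begin{equation}\label{eq:odd}
\ve^2\partial_tg^\ve+\cT^\ve W^{\rm ev}=q^\ve,\qquad q^\ve=\frac{\cC[W]-\cC[W^\vee]}{2\ve}+\Ce g^\ve+\ve^2\cS g^\ve,
\end{equation}
where $\cT^\ve$ contains the field $E^\ve$. The Lipschitz estimate \eqref{eq:lip} gives the bound on which the proof rests:
\begin{equation}\label{eq:key}
\|q^\ve(t,x)\|_1\le C\|g^\ve(t,x)\|_2 .
\end{equation}

\noindent\emph{Step 2: strong convergence of the moments.} Let $I'\subset I$ be the set of regular values of $\omega$. Its complement in $I$ is finite, by analyticity. On $I'$ the matrix $a(s)=\int v\otimes v\,dm_s$ is smooth, and it is positive definite by (DR4). Given $\zeta\in C_c^\infty(I')$ and $1\le i\le d$, set
\begin{equation}\label{eq:test}
\varphi=\zeta(\omega)\,\big(a(\omega)^{-1}v\big)_i,\qquad\text{so that}\qquad\Pi(v_l\varphi)=\delta_{il}\,\zeta(\omega).
\end{equation}
Integrating \eqref{eq:odd} against $\varphi$ in $k$ gives
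\begin{equation}\label{eq:grad}
\partial_i\int\zeta(\omega)W=\int\varphi\,q^\ve+E^\ve\cdot\int\nabla\varphi\;W^{\rm ev}-\ve^2\partial_t\int\varphi\,g^\ve-\dv\int v\varphi\,(W^{\rm ev}-\Pi W).
\end{equation}
The first two terms on the right are bounded in $L^2((0,T)\times X)$, by \eqref{eq:key}. The last two tend to zero in $H^{-1}((0,T)\times X)$. The left side is thus precompact in $H^{-1}$.

The functions $1$ and $\omega$ are limits in $L^1(dk)$ of functions $\zeta(\omega)$, and $W$ is bounded. Therefore $\nabla_xu^\ve$ is precompact in $H^{-1}((0,T)\times X)$. For each component of $u^\ve$, the space-time field $(u^\ve,J^\ve)$ has divergence bounded in $L^2$, and the field $(u^\ve,0)$ has curl precompact in $H^{-1}$. By the div-curl lemma \cite{Mu}, their product $|u^\ve|^2$ converges to $|u|^2$ in distributions. As $u^\ve$ is bounded, $u^\ve\to u$ in $L^2((0,T)\times X)$.

\medskip\noindent\emph{Step 3: local equilibrium.} We may assume that $u^\ve\to u$ and $D(W^\ve)\to0$ at almost every $(t,x)$. By \eqref{eq:H} and Fatou's lemma, also $\liminf\Ds(W^\ve)<\infty$ almost everywhere. Propositions~\ref{prop:loc} and~\ref{prop:class} show that $u(t,x)=\iota^*M(t,x)$ for exactly one $M(t,x)\in\cM$. This function is measurable, since $\iota^*$ is continuous and injective on the $\sigma$-compact set $\cM$. The same propositions show that, for every $\Lambda<\infty$,
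\[
1_{\{\Ds(W^\ve)\le\Lambda\}}\,\|W^\ve-M\|_2\to0\qquad\text{for almost every }(t,x).
\]
The set where $\Ds(W^\ve)>\Lambda$ has measure at most $C/\Lambda$. Hence $W^\ve\to M$ in $L^2((0,T)\times X\times\T^d)$. Since $M$ is even, $W^\vee$ has the same limit.

\medskip\noindent\emph{Step 4: the entropy production.} Each of $\Dee$ and $\Del$ is an integral of an expression $|\ell(W)\,\Xi(W)|^2$, where $\Xi$ is a polynomial in the matrices $W_i$ and $\ell$ is a self-adjoint weight. For $\Dee$ take the $4\times4$ matrix
\[
\Xi(W)=(W_1\otimes W_2)P_{\rm s}(\tilde W_3\otimes\tilde W_4)-(\tilde W_1\otimes\tilde W_2)P_{\rm s}(W_3\otimes W_4),
\]
where $P_{\rm s}$ projects onto the antisymmetric vector of $\mathbb C^2\otimes\mathbb C^2$. In the product eigenbases its entries have squared modulus $\frac14\theta(A-B)^2$. The operator $\ell$ multiplies each entry by the square root of $\pi(\log A-\log B)/(A-B)$. For $\Del$ take $\Xi(W)=W_1-W_2$, with the square root of $\frac12(h(w_1)-h(w_2))/(w_1-w_2)$ as multiplier.

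In both cases the multiplier is bounded below by a positive constant, and it extends continuously to the closed unit square with the value $\infty$ at its singularities. So $\ell_\Lambda=\min(\ell,\Lambda)$ is a bounded continuous function of the matrices $W_i$.

By \eqref{eq:H}, $\ve^{-1}\Xi(W^\ve)$ has a weak limit $\bar\Xi$ in $L^2(dt\,dx\,d\mu)$, respectively $L^2(dt\,dx\,dm)$. By Step 3, $\ell_\Lambda(W^\ve)\to\ell_\Lambda(M)$ in measure on bounded time intervals. Under reversal of all momenta, the odd part of $\bar\Xi$ is
\[
\lim_{\ve\to0}\frac{\Xi(W)-\Xi(W^\vee)}{2\ve}=\Xi'(M)g .
\]
The two measures and $\ell_\Lambda(M)$ are invariant under this reversal, so even and odd parts are orthogonal. Integrating over $[0,t]\times X$ and the momenta, we obtain
\[
\liminf_{\ve\to0}\ \ve^{-2}\int|\ell(W^\ve)\,\Xi(W^\ve)|^2\ \ge\ \int|\ell_\Lambda(M)\,\bar\Xi|^2\ \ge\ \int|\ell_\Lambda(M)\,\Xi'(M)g|^2 .
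\]
Let $\Lambda\to\infty$. Outside $\cO$ the elastic weight is infinite, which forces $g(k_1)=g(k_2)$ $m$-almost everywhere. Thus $g=\Pi g$ there. As $g$ is odd,
\begin{equation}\label{eq:gzero}
g=0\qquad\text{outside }\cO .
\end{equation}
On $\cO$ we have $\Xi(M)=0$. The sum of the two momentum integrals is then $\mathfrak q_\lambda(g)$, by \eqref{eq:q} and the density of bounded functions. Passing to the limit in \eqref{eq:H} yields, for almost every $t$,
\begin{equation}\label{eq:Hlim}
\int_X\cH(M(t))+\int_0^t\!\!\int_X\big(\mathcal D+\Ds(M)\big)\le\lim_{\ve\to0}\int_X\cH(W^\ve(0)),\qquad\mathcal D=1_\cO\,\mathfrak q_\lambda(g).
\end{equation}

\noindent\emph{Step 5: the constitutive law.} Write $L_M=\cC'[M]+\Ce$. By \eqref{eq:taylor},
\[
\|q^\ve-L_Mg^\ve\|_1\le C\|g^\ve\|_2\big(\|W^\ve-M\|_2+\ve^2\big),
\]
and the right side tends to zero in $L^1((0,T)\times X)$. The operator $L_M$ does not depend on $\ve$ and is bounded from $L^2$ to $L^1$. The limit of \eqref{eq:odd} is therefore
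\begin{equation}\label{eq:cell}
\cT M=L_Mg\qquad\text{in the sense of distributions.}
\end{equation}

It remains to justify the chain rule on $\cO$. By \eqref{eq:grad}, $\int\zeta(\omega)M\,dk$ belongs to $L^2((0,T);H^1(X))$ for all $\zeta\in C_c^\infty(I')$. Fix such a function $\zeta_0\ge0$, not identically zero, and set $z=\iota^*(\zeta_0(\omega)M)$. On $\cO$ we have $z=\nabla\Phi_0(\lambda)$, where
\[
\Phi_0(\lambda)=\int\zeta_0(\omega)\tr\log(1+e^{\iota\lambda})\,dk .
\]
The Hessian of $\Phi_0$ is positive definite, so $\nabla\Phi_0$ is a diffeomorphism of $\V$ onto an open set $\mathcal Z$. Outside $\cO$ we have $z\notin\mathcal Z$, by the last argument in the proof of Proposition~\ref{prop:class} with the weight $\zeta_0$. For $\xi\in C^1_c(\V)$, the function $1_\cO\,\xi(\lambda)$ is thus a compactly supported $C^1$ function of $z\in L^2((0,T);H^1)$. This proves the first condition of Definition~\ref{def:weak}, with $\nabla\lambda=\Phi_0''(\lambda)^{-1}\nabla z$.

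Now let $\varphi\in C_c^\infty(\omega^{-1}(I'))$. The components of $\Pi(v\varphi)$ have the form $\zeta(\omega)$, so $\int v\varphi M\,dk$ lies in $L^2((0,T);H^1)$. On the part of $\cO$ where $|\lambda|\le\Lambda$, it coincides with a function $\xi(\lambda)$ as above. Two Sobolev functions have the same gradient almost everywhere on the set where they agree. Hence, almost everywhere on $\cO$,
\[
\dv\int v\varphi\,M\,dk-E\cdot\int\nabla\varphi\;M\,dk=\int\varphi\,\chi_\lambda\Gamma Y\,dk .
\]
Compare this with \eqref{eq:cell} for a countable dense set of $\varphi$. We find $L_\lambda g=\chi_\lambda\Gamma Y$ on $\cO$. Together with \eqref{eq:gzero} and \eqref{eq:cell}, this is the second condition of Definition~\ref{def:weak}. Lemma~\ref{lem:lin} and \eqref{eq:gzero} give
\[
J=-1_\cO K(\lambda)Y,\qquad\mathcal D=1_\cO\,Y\cdot K(\lambda)Y\ge c|J|^2 .
\]
By Step 1 the third condition holds as well. \qed

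\section{Proofs of Theorems \ref{th:strong} and \ref{th:steady}}\label{sec:further}

\begin{proof}[Proof of Theorem \ref{th:strong}]
We show that every limit $M$ from Theorem~\ref{th:limit} equals $M_{\bar\lambda}$. A bar marks the quantities which belong to $\bar\lambda$, and $j=\tr J^\rho$. Let $\Phi(\lambda)=\int\tr\log(1+e^{\iota\lambda})\,dk$, so that $\nabla\Phi(\lambda)=\iota^*M_\lambda$. Since $\phi''\ge4$, the relative entropy satisfies
\[
R=\cH(M)-\bar\lambda\cdot u+\Phi(\bar\lambda)\ge2\|M-M_{\bar\lambda}\|_2^2\ge c|u-\bar u|^2 .
\]
The map $\nabla\Phi$ is a diffeomorphism onto an open set which does not contain the moments of any Fermi sea. Let $\mathcal G$ be the part of $\cO$ where $|\lambda-\bar\lambda|\le1$. As $\bar\lambda$ is bounded, $R\ge c|\lambda-\bar\lambda|^2$ on $\mathcal G$, and $R\ge c$ elsewhere.

Test \eqref{eq:bal} with $\bar\lambda$ and use \eqref{eq:Hlim}. The initial terms cancel by hypothesis. For almost every $t$ we get
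\[
\int_XR(t)\le-\int_0^t\!\!\int_X\Big(\mathcal D+\Ds(M)+\bar Y\cdot J+\bar b\,(E-\bar E)\cdot j+\tr(\bar\alpha\,\cS\rho)+\partial_t\bar\lambda\cdot(u-\bar u)\Big).
\]
Choose $\xi\in C_c^1(\V;\V)$ equal to the identity on the unit ball, and put $\vartheta=(\vartheta^\alpha,\vartheta^b)=1_\cO\,\xi(\lambda-\bar\lambda)$. This is a $C^1$ function of $(z,\bar\lambda)$, so it lies in $L^2((0,T);H^1)$. Moreover $|u-\bar u-\Phi''(\bar\lambda)\vartheta|\le CR$. The last term above is thus $\partial_t\bar u\cdot\vartheta+O(R)$. Testing the equation for $\bar u$ with $\vartheta$, we arrive at $\int_XR(t)\le\int_0^t\!\int_X(CR-\Sigma)$, where
\begin{align*}
\Sigma={}&\mathcal D+\Ds(M)+\bar Y\cdot J+\bar b\,(E-\bar E)\cdot j+\tr(\bar\alpha\,\cS\rho)\\
&+\bar J\cdot\nabla\vartheta+\tr(\vartheta^\alpha\cS\bar\rho)+\vartheta^b\,\bar E\cdot\bar j .
\end{align*}

On $\mathcal G$ we have $\vartheta=\lambda-\bar\lambda$, $\mathcal D=-Y\cdot J$ and $\Ds(M)=-\tr(\alpha\,\cS\rho)$. Therefore
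\[
\Sigma=-(Y-\bar Y)\cdot(J-\bar J)-\tr\big((\alpha-\bar\alpha)\,\cS(\rho-\bar\rho)\big)+(E-\bar E)\cdot(\bar b\,j-b\,\bar j).
\]
Since $Y=-K(\lambda)^{-1}J$, the first term is at least $c|J-\bar J|^2-C|\lambda-\bar\lambda|^2$. Hence $\Sigma\ge-C(R+|E-\bar E|^2)$ on $\mathcal G$.

Outside $\mathcal G$ we use $|\nabla\vartheta|\le C(1+|J|)$, which holds because $\lambda$ is bounded wherever $\nabla\vartheta\ne0$. With $\mathcal D\ge c|J|^2$ and $\Ds\ge0$, this gives $\Sigma\ge-C\ge-C'R$. Finally $\int_X|E-\bar E|^2\le C\int_XR$. Gr\"onwall's lemma shows that $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:steady}]
Consider first the time-dependent problem with the given inflow. The characteristics are straight segments which start at $t=0$ or on the boundary. The construction of Sec.~\ref{sec:ivp} for a prescribed field applies to them, because the differences estimated there vanish at the starting points. It gives a semigroup $S_t$ on the convex, weakly compact set $\{0\le W\le1\}\subset L^2(X\times\T^d)$.

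Each $S_t$ is weakly continuous. To see this, let $W_n$ be solutions whose initial data converge weakly, and extract a weak limit $W$. The functions $(\partial_t+\ve^{-1}v\cdot\nabla_x)W_n$ are bounded in $L^2$ by Lemma~\ref{lem:lip}. By (DR4) and $\int v\,dk=0$, the set $\{k:\tau+v(k)\cdot y=0\}$ is null whenever $(\tau,y)\ne0$. Under these two conditions the averages $\int\varphi W_n\,dk$ are precompact in $L^2_{\rm loc}$ for every continuous $\varphi$ \cite{GLPS}. Along a subsequence, $W_n(t,x,\cdot)\wto W(t,x,\cdot)$ for almost every $(t,x)$. Lemma~\ref{lem:weak} then gives $\cQ[W_n]\wto\cQ[W]$. We may therefore pass to the limit in the integrated equation at each time, and uniqueness identifies $W$.

By the Schauder-Tychonoff theorem, the fixed point sets of $S_{2^{-l}}$, $l\in\mathbb N$, are nonempty. They are weakly compact and nested, so they have a common point. By continuity in time it is a steady state.

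Now let $W=W^\ve$ be any steady state, and write $\lr=(\alpha_{\rm r},b_{\rm r})$. The function
\[
R_{\rm r}=\tr\big(\phi(W)-(\iota\lr)W+\log(1+e^{\iota\lr})\big)\ge2|W-M_{\lr}|^2
\]
vanishes on the incoming boundary. Differentiate it along characteristics, with $\phi$ regularized as in the proof of \eqref{eq:H}, and integrate. Using the conservation laws and $\Gamma^*M_{\lr}=0$, we obtain
\[
\frac2\ve\int_{\partial X}\!\int|v\cdot\hat n|\,|W-M_{\lr}|^2\,dk+\int_X\big(\ve^{-2}D(W)+\Ds(W)\big)\le-\int_X\big(\nabla\lr\cdot J^\ve+\tr(\alpha_{\rm r}\,\cS\rho^\ve)\big).
\]
Since $|J^\ve|^2\le C\ve^{-2}D(W)$, the left side is bounded uniformly in $\ve$. This bound replaces \eqref{eq:H}. The compactness and identification arguments of Sec.~\ref{sec:limit} are local in $x$. Applied to $W^\ve$ on a fixed time interval, they give a time-independent weak solution and the asserted convergence.

The same bound shows that $W^\ve\to M_{\lr}$ on the boundary, in $L^2$ with the weight $|v\cdot\hat n|$. For the odd function $\varphi$ in \eqref{eq:test}, equation \eqref{eq:odd} reads $\dv\int v\varphi W^\ve\,dk=\int\varphi\,q^\ve\,dk$, and the right side is bounded in $L^2(X)$. Passing to the limit in Green's formula, for each $i$, shows that $\int\zeta(\omega)M\,dk\in H^1(X)$ has the trace $\int\zeta(\omega)M_{\lr}\,dk$. Thus $z$ has the trace $\nabla\Phi_0(\lr)$, and the boundary condition follows.

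If $J=0$, then $\nabla\lambda=0$ on $\cO$. Every function $1_\cO\,\xi(\lambda)$ is then constant, so $\lr$ is constant on $\partial X$.
\end{proof}

\appendix
\section{Nearest neighbor hopping}\label{sec:nn}

\begin{proposition}
If $d\ge3$, then $\omega(k)=-\sum_{l=1}^d\cos2\pi k^l$ satisfies {\rm(DR1)--(DR4)}.
\end{proposition}

\begin{proof}
The first three conditions are proved in \cite[Appendix A]{LMS}. The function $\omega$ is analytic, and $I=(-d,d)$. Given $s\in I$, choose $y\in(0,\frac12)$ with $-d\cos2\pi y=s$. The points $(\pm y,\dots,\pm y)$ have energy $s$. Their velocities $2\pi\sin(2\pi y)\,(\pm1,\dots,\pm1)$ span $\R^d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} C.~Bardos, F.~Golse, and C.~D. Levermore, {\it Fluid dynamic limits of kinetic equations II}, Comm. Pure Appl. Math. {\bf 46} (1993) 667--753.

\bibitem{BD} N.~Ben Abdallah and P.~Degond, {\it On a hierarchy of macroscopic models for semiconductors}, J. Math. Phys. {\bf 37} (1996) 3306--3333.

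\bibitem{BDeG} N.~Ben Abdallah, P.~Degond, and S.~G\'enieys, {\it An energy-transport model for semiconductors derived from the Boltzmann equation}, J. Stat. Phys. {\bf 84} (1996) 205--231.

\bibitem{BDG} N.~Ben Abdallah, L.~Desvillettes, and S.~G\'enieys, {\it On the convergence of the Boltzmann equation for semiconductors toward the energy transport model}, J. Stat. Phys. {\bf 98} (2000) 835--870.

\bibitem{BK} J.~Bricmont and A.~Kupiainen, {\it Towards a derivation of Fourier's law for coupled anharmonic oscillators}, Commun. Math. Phys. {\bf 274} (2007) 555--626.

\bibitem{DGJ} P.~Degond, S.~G\'enieys, and A.~J\"ungel, {\it A system of parabolic equations in nonequilibrium thermodynamics including thermal and electrical effects}, J. Math. Pures Appl. {\bf 76} (1997) 991--1015.

\bibitem{Do} J.~Dolbeault, {\it Kinetic models and quantum effects: a modified Boltzmann equation for Fermi-Dirac particles}, Arch. Ration. Mech. Anal. {\bf 127} (1994) 101--131.

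\bibitem{EGKM} R.~Esposito, Y.~Guo, C.~Kim, and R.~Marra, {\it Non-isothermal boundary in the Boltzmann theory and Fourier law}, Commun. Math. Phys. {\bf 323} (2013) 177--239.

\bibitem{Fi} J.~Fischer, {\it Weak-strong uniqueness of solutions to entropy-dissipating reaction-diffusion equations}, Nonlinear Anal. {\bf 159} (2017) 181--207.

\bibitem{FLMS} M.~L.~R. F\"urst, J.~Lukkarinen, P.~Mei, and H.~Spohn, {\it Derivation of a matrix-valued Boltzmann equation for the Hubbard model}, arXiv:1306.0934.

\bibitem{FMS} M.~L.~R. F\"urst, C.~B. Mendl, and H.~Spohn, {\it Matrix-valued Boltzmann equation for the Hubbard chain}, Phys. Rev. E {\bf 86} (2012) 031122.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis, {\it Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. {\bf 76} (1988) 110--125.

\bibitem{GP} F.~Golse and F.~Poupaud, {\it Limite fluide des \'equations de Boltzmann des semi-conducteurs pour une statistique de Fermi-Dirac}, Asymptotic Anal. {\bf 6} (1992) 135--160.

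\bibitem{GSR} F.~Golse and L.~Saint-Raymond, {\it The Navier-Stokes limit of the Boltzmann equation for bounded collision kernels}, Invent. Math. {\bf 155} (2004) 81--161.

\bibitem{JPT} S.~Jin, L.~Pareschi, and G.~Toscani, {\it Uniformly accurate diffusive relaxation schemes for multiscale transport equations}, SIAM J. Numer. Anal. {\bf 38} (2000) 913--936.

\bibitem{Ju} A.~J\"ungel, {\it Transport Equations for Semiconductors}, Lecture Notes in Physics 773, Springer, Berlin, 2009.

\bibitem{LT} P.-L. Lions and G.~Toscani, {\it Diffusive limit for finite velocity Boltzmann kinetic models}, Rev. Mat. Iberoamericana {\bf 13} (1997) 473--513.

\bibitem{Lu} X.~Lu, {\it On spatially homogeneous solutions of a modified Boltzmann equation for Fermi-Dirac particles}, J. Stat. Phys. {\bf 105} (2001) 353--388.

\bibitem{LMS} J.~Lukkarinen, P.~Mei, and H.~Spohn, {\it Global well-posedness of the spatially homogeneous Hubbard-Boltzmann equation}, Comm. Pure Appl. Math. {\bf 68} (2015) 758--807. Statements are numbered as in the arXiv version.

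\bibitem{MNST} P.~S. Madsen, P.~T. Nam, H.~Spohn, and M.-B. Tran, {\it On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas}, arXiv:2605.13499.

\bibitem{MM} P.~Marcati and A.~Milani, {\it The one-dimensional Darcy's law as the limit of a compressible Euler flow}, J. Differential Equations {\bf 84} (1990) 129--147.

\bibitem{MT} N.~Masmoudi and M.~L. Tayeb, {\it Diffusion limit of a semiconductor Boltzmann-Poisson system}, SIAM J. Math. Anal. {\bf 38} (2007) 1788--1807.

\bibitem{Mu} F.~Murat, {\it Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 5} (1978) 489--507.

\bibitem{St} R.~Stratton, {\it Diffusion of hot and cold electrons in semiconductor barriers}, Phys. Rev. {\bf 126} (1962) 2002--2014.

\bibitem{ZJ} N.~Zamponi and A.~J\"ungel, {\it Global existence analysis for degenerate energy-transport models for semiconductors}, J. Differential Equations {\bf 258} (2015) 2339--2363.

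\end{thebibliography}
\end{document}
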